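\documentclass[oneside]{amsart}

\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\chit}{\chi_{\mathrm{top}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mass}{mass}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\title[On the growth of the cohomology of $\GL_n(\Z)$]
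{On the growth of the cohomology of $\GL_n(\Z)$ and the top weight cohomology of $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic behavior of the Lefschetz number of lattice duality on the rational cohomology of $\GL_n(\Z)$. We deduce that the logarithm of the total Betti number of $\GL_n(\Z)$ has order $n^2\log n$. The same holds, with $n=g$, for the top weight cohomology of the moduli space $\A_g$ of principally polarized abelian varieties. The proof also shows that the Euler characteristic of $\A_g$ is asymptotically twice its orbifold Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $P_n$ be the cone of positive definite real symmetric $n\times n$ matrices. The group $\GL_n(\Z)$ acts on it by $X\mapsto\gamma X\gamma^T$, and the quotient is the moduli space of \emph{Euclidean lattices} of rank $n$. The rational cohomology of this space is $H(\GL_n(\Z);\Q)=\bigoplus_i H^i(\GL_n(\Z);\Q)$. Passing to the \emph{dual lattice} is the involution $X\mapsto X^{-1}$, which corresponds to the automorphism $\theta(\gamma)=(\gamma^{T})^{-1}$ of $\GL_n(\Z)$. For $\varepsilon\in\{0,1\}$, its \emph{Lefschetz number} is
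\[
\Lambda_n^\varepsilon\;=\;\sum_i(-1)^i\,\tr\bigl(\theta\,\big|\,H^i(\GL_n(\Z);{\det}^{\varepsilon})\bigr).
\]
The coefficients are $\Q$, with $\gamma$ acting by $\det(\gamma)^\varepsilon$ and $\theta$ acting trivially. If $n$ is odd, the cohomology with $\varepsilon=1$ vanishes. With $\zeta$ the Riemann zeta function, put
\[
Z_n\;=\;\prod_{1\le i\le n/2}\zeta(1-2i).
\]
Our main theorem computes $\Lambda^\varepsilon_n$ for large $n$.

\begin{theorem}\label{thm:lef}
As $n\to\infty$,
\[
\Lambda_n^\varepsilon\;=\;\bigl(1+\bigO(n^{-n/11})\bigr)\cdot
\begin{cases}
Z_n&\text{if $n$ is even and $\varepsilon\in\{0,1\}$,}\\
2Z_n&\text{if $n$ is odd and $\varepsilon=0$.}
\end{cases}
\]
\end{theorem}

The trace of an involution is bounded by the dimension of the space on which it acts. This gives the lower bound in the next statement. The upper bound comes from a volume estimate.

\begin{theorem}\label{thm:GL}
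There is a constant $C'$ with the following property. If $0<C<(2\pi e^{3/2})^{-1}=0.0355\ldots$, then for all sufficiently large $n$,
\[
(Cn)^{n^2/4}\;<\;\dim H(\GL_n(\Z);\Q)\;\le\;\dim H(\SL_n(\Z);\Q)\;<\;(C'n)^{5n^2/4}.
\]
\end{theorem}

The groups $\GL_n(\Z)$ are the usual point of comparison for mapping class groups, for $\mathrm{Out}(F_n)$, and for Kontsevich's graph complexes. For each of these, super-exponential growth of the cohomology has been read off from the Euler characteristic. This was done by Harer and Zagier for the moduli space of curves $\M_g$ \cite{HZ}, by Borinsky and Vogtmann for $\mathrm{Out}(F_n)$ \cite{BV}, and by Borinsky for the commutative graph complex \cite{Bor}. For $\GL_n(\Z)$ the method yields nothing. Its orbifold Euler characteristic vanishes for $n\ge3$ \cite{Harder}, and the alternating sum of its Betti numbers vanishes for $n>10$ \cite{Hor}. Theorem~\ref{thm:lef} provides a substitute.

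To our knowledge, the best earlier lower bounds on $\dim H(\SL_n(\Z);\Q)$ are exponential in $n$. Brown, Chan, Galatius, and Payne proved such bounds, even in individual degrees, by means of a Hopf algebra structure \cite{BCGP}. Brown, Panzer, and Portner embedded the motivic Lie algebra into the cohomology of the general linear groups \cite{BPP}. Boxer, Calegari, and Gee constructed the first cuspidal classes, for $n=79,105,106$ \cite{BCG}. Functoriality from classical groups suggests growth on the scale of Theorem~\ref{thm:GL}, but our proof uses no automorphic representations. It does not locate the degrees of the classes, does not decide whether they are cuspidal, and leaves the gap between the exponents $1/4$ and $5/4$ open.

\subsection{Implications for the top weight cohomology of \texorpdfstring{$\A_g$}{Ag}}

By a theorem of Chan, Galatius, and Payne \cite{CGP}, the commutative graph complex computes the top weight cohomology of $\M_g$. Borinsky's formula therefore shows that this cohomology has dimension at least $(cg)^g$ for large even $g$ and $(cg)^{g/2}$ for large odd $g$, with a constant $c>0$ \cite{Bor}. For the moduli space $\A_g$ of principally polarized abelian varieties, the role of graphs is played by Voronoi's perfect cones \cite{BBCMMW}, and exponential growth was proved in \cite{BCGP}. We obtain the counterpart of Borinsky's theorem.

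\begin{theorem}\label{thm:top}
There is a constant $C'$ such that, for $C$ as in Theorem~\ref{thm:GL} and all sufficiently large $g$,
\[
(Cg)^{g^2/4}\;<\;\dim\Gr^W_{g(g+1)}H(\A_g;\Q)\;<\;(C'g)^{5g^2/4}.
\]
\end{theorem}

The graph complex of rank $g$ has dimension $\exp(\bigO(g\log g))$. So the classes that come from graphs by way of the tropical Torelli map span a vanishing fraction of the top weight cohomology of $\A_g$.

\subsection{The Euler characteristic of \texorpdfstring{$\A_g$}{Ag}}

Harder showed that the orbifold Euler characteristic of $\A_g$ is $Z_{2g}$ \cite{Harder}. The classical Euler characteristic $\chit(\A_g)=\sum_i(-1)^i\dim H^i(\A_g;\Q)$ also receives a contribution from every torsion class of $\Sp_{2g}(\Z)$. Ta\"ibi has computed it for small $g$ \cite[Appendix]{HT}. For the commutative graph complex of odd rank, the contributions of automorphisms dominate \cite{Bor}. For $\A_g$, only the center matters in the limit.

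\begin{theorem}\label{thm:Ag}
$\chit(\A_g)=\bigl(2+\bigO(g^{-2g/11})\bigr)\prod_{i=1}^g\zeta(1-2i)$ as $g\to\infty$.
\end{theorem}

\subsection{Origins of the method}

Lefschetz numbers of involutions are a classical source of cohomology for arithmetic groups; see \cite{BLS}. The closest earlier work is that of Rohlfs \cite{Ro}, who studied the Lefschetz number of $\theta$ for congruence subgroups of $\SL_n(\Z)$ through Euler characteristics of orthogonal groups. Weselmann \cite{We} compared twisted Lefschetz numbers for general linear groups with ordinary ones for symplectic groups, which suggests the agreement of the odd case of Theorem~\ref{thm:lef} with Theorem~\ref{thm:Ag}.

What we add is an estimate for all the torsion terms at level one that is uniform as $n\to\infty$ (Proposition~\ref{prop:error}). The idea of bounding the mass of lattices with an automorphism by splitting them into eigenlattices goes back at least to Bannai's work on definite unimodular lattices \cite{Ba}. Our upper bound adapts van Woerden's volume argument for counting perfect forms \cite{vW}.

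\subsection{Outline}

Section~\ref{sec:sum} writes $\Lambda_n^\varepsilon$ and $\chit(\A_g)$ as sums over lattices with an automorphism of finite order. Section~\ref{sec:split} splits such a lattice into cyclotomic pieces and bounds the index of their sum. In Section~\ref{sec:mass}, we estimate the masses of the pieces. The leading terms are evaluated in Section~\ref{sec:main}. Section~\ref{sec:asymp} shows that all other terms are negligible and proves Theorems~\ref{thm:lef} and~\ref{thm:Ag}. Theorems~\ref{thm:GL} and~\ref{thm:top} are proved in Section~\ref{sec:vor}. All constants implied by the $\bigO$-notation are absolute.

\section{Lefschetz numbers as sums over bilinear forms}\label{sec:sum}

We write $\chi(\Gamma)\in\Q$ for the orbifold Euler characteristic of an arithmetic group $\Gamma$. It is multiplicative on direct products, and $\chi(\Gamma')=[\Gamma:\Gamma']\,\chi(\Gamma)$ for a subgroup $\Gamma'$ of finite index. Harder's formula reads $\chi(\Sp_n(\Z))=Z_n$ for even $n$.

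\begin{definition}
A \emph{periodic lattice} is a free abelian group $L$ of finite rank, together with a nondegenerate bilinear form $b\colon L\times L\to\Z$ and an automorphism $\sigma$ of finite order that preserves $b$. We require it to be of one of two types:
\begin{align*}
b(y,x)&=b(\sigma x,y)\quad\text{(linear type)},&
b(y,x)&=-b(x,y)\quad\text{(symplectic type)}.
\end{align*}
Isomorphisms preserve $b$ and commute with $\sigma$. We write $\det L$ for the determinant of $b$, and call $L$ \emph{unimodular} if $\det L=\pm1$.
\end{definition}

Let $\U_n^{\mathrm{lin}}$ and $\U_n^{\mathrm{sp}}$ be the sets of isomorphism classes of unimodular periodic lattices of rank $n$ of the two types.

\begin{proposition}\label{prop:sum}
These sets are finite, and
\begin{align*}
\Lambda_n^\varepsilon&\;=\sum_{L\in\U_n^{\mathrm{lin}}}(\det L)^\varepsilon\,\chi(\Aut L),&
\chit(\A_g)&\;=\sum_{L\in\U_{2g}^{\mathrm{sp}}}\chi(\Aut L).
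\end{align*}
\end{proposition}

\begin{proof}
An arithmetic group $\Gamma$ has a cocompact classifying space for proper actions \cite{Ji}, and hence finitely many conjugacy classes of elements of finite order. For a character $\psi\colon\Gamma\to\{\pm1\}$, a formula of K.~S.~Brown \cite{KB} (see also \cite{Hor}) states that
\begin{equation}\label{eq:brown}
\sum_i(-1)^i\dim H^i(\Gamma;\psi)\;=\;\sum_{[s]}\psi(s)\,\chi(C_\Gamma(s)).
\end{equation}
The sum runs over these conjugacy classes, and $C_\Gamma(s)$ is the centralizer. Up to isomorphism there is only one unimodular alternating form of rank $2g$. So the case $\Gamma=\Sp_{2g}(\Z)$, $\psi=1$ is the second identity.

For the first, put $G=\GL_n(\Z)$ and $\Gamma=G\rtimes\langle\theta\rangle$. This is an arithmetic group: embed it into $\GL_{2n}(\Z)$ by sending $\gamma$ to $\mathrm{di``````latex
\documentclass[oneside]{amsart}

\usepackage[a4paper]{geometry}
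\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\chit}{\chi_{\mathrm{top}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mass}{mass}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\title[On the growth of the cohomology of $\GL_n(\Z)$]
{On the growth of the cohomology of $\GL_n(\Z)$ and the top weight cohomology of $\A_g$}

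\begin{document}

\begin{abstract}
We determine the asymptotic behavior of the Lefschetz number of lattice duality on the rational cohomology of $\GL_n(\Z)$. We deduce that the logarithm of the total Betti number of $\GL_n(\Z)$ has order $n^2\log n$. The same holds, with $n=g$, for the top weight cohomology of the moduli space $\A_g$ of principally polarized abelian varieties. The proof also shows that the Euler characteristic of $\A_g$ is asymptotically twice its orbifold Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $P_n$ be the cone of positive definite real symmetric $n\times n$ matrices. The group $\GL_n(\Z)$ acts on it by $X\mapsto\gamma X\gamma^T$, and the quotient is the moduli space of \emph{Euclidean lattices} of rank $n$. The rational cohomology of this space is $H(\GL_n(\Z);\Q)=\bigoplus_i H^i(\GL_n(\Z);\Q)$. Passing to the \emph{dual lattice} is the involution $X\mapsto X^{-1}$, which corresponds to the automorphism $\theta(\gamma)=(\gamma^{T})^{-1}$ of $\GL_n(\Z)$. For $\varepsilon\in\{0,1\}$, its \emph{Lefschetz number} is
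\[
\Lambda_n^\varepsilon\;=\;\sum_i(-1)^i\,\tr\bigl(\theta\,\big|\,H^i(\GL_n(\Z);{\det}^{\varepsilon})\bigr).
\]
The coefficients are $\Q$, with $\gamma$ acting by $\det(\gamma)^\varepsilon$ and $\theta$ acting trivially. If $n$ is odd, the cohomology with $\varepsilon=1$ vanishes. With $\zeta$ the Riemann zeta function, put
\[
Z_n\;=\;\prod_{1\le i\le n/2}\zeta(1-2i).
\]
Our main theorem computes $\Lambda^\varepsilon_n$ for large $n$.

\begin{theorem}\label{thm:lef}
As $n\to\infty$,
\[
\Lambda_n^\varepsilon\;=\;\bigl(1+\bigO(n^{-n/11})\bigr)\cdot
\begin{cases}
Z_n&\text{if $n$ is even and $\varepsilon\in\{0,1\}$,}\\
2Z_n&\text{if $n$ is odd and $\varepsilon=0$.}
\end{cases}
\]
\end{theorem}

The trace of an involution is bounded by the dimension of the space on which it acts. This gives the lower bound in the next statement. The upper bound comes from a volume estimate.

\begin{theorem}\label{thm:GL}
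There is a constant $C'$ with the following property. If $0<C<(2\pi e^{3/2})^{-1}=0.0355\ldots$, then for all sufficiently large $n$,
\[
(Cn)^{n^2/4}\;<\;\dim H(\GL_n(\Z);\Q)\;\le\;\dim H(\SL_n(\Z);\Q)\;<\;(C'n)^{5n^2/4}.
\]
\end{theorem}

The groups $\GL_n(\Z)$ are the usual point of comparison for mapping class groups, for $\mathrm{Out}(F_n)$, and for Kontsevich's graph complexes. For each of these, super-exponential growth of the cohomology has been read off from the Euler characteristic. This was done by Harer and Zagier for the moduli space of curves $\M_g$ \cite{HZ}, by Borinsky and Vogtmann for $\mathrm{Out}(F_n)$ \cite{BV}, and by Borinsky for the commutative graph complex \cite{Bor}. For $\GL_n(\Z)$ the method yields nothing. Its orbifold Euler characteristic vanishes for $n\ge3$ \cite{Harder}, and the alternating sum of its Betti numbers vanishes for $n>10$ \cite{Hor}. Theorem~\ref{thm:lef} provides a substitute.

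To our knowledge, the best earlier lower bounds on $\dim H(\SL_n(\Z);\Q)$ are exponential in $n$. Brown, Chan, Galatius, and Payne proved such bounds, even in individual degrees, by means of a Hopf algebra structure \cite{BCGP}. Brown, Panzer, and Portner embedded the motivic Lie algebra into the cohomology of the general linear groups \cite{BPP}. Boxer, Calegari, and Gee constructed the first cuspidal classes, for $n=79,105,106$ \cite{BCG}. Functoriality from classical groups suggests growth on the scale of Theorem~\ref{thm:GL}, but our proof uses no automorphic representations. It does not locate the degrees of the classes, does not decide whether they are cuspidal, and leaves the gap between the exponents $1/4$ and $5/4$ open.

\subsection{Implications for the top weight cohomology of \texorpdfstring{$\A_g$}{Ag}}

By a theorem of Chan, Galatius, and Payne \cite{CGP}, the commutative graph complex computes the top weight cohomology of $\M_g$. Borinsky's formula therefore shows that this cohomology has dimension at least $(cg)^g$ for large even $g$ and $(cg)^{g/2}$ for large odd $g$, with a constant $c>0$ \cite{Bor}. For the moduli space $\A_g$ of principally polarized abelian varieties, the role of graphs is played by Voronoi's perfect cones \cite{BBCMMW}, and exponential growth was proved in \cite{BCGP}. We obtain the counterpart of Borinsky's theorem.

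\begin{theorem}\label{thm:top}
There is a constant $C'$ such that, for $C$ as in Theorem~\ref{thm:GL} and all sufficiently large $g$,
\[
(Cg)^{g^2/4}\;<\;\dim\Gr^W_{g(g+1)}H(\A_g;\Q)\;<\;(C'g)^{5g^2/4}.
\]
\end{theorem}

The graph complex of rank $g$ has dimension $\exp(\bigO(g\log g))$. So the classes that come from graphs by way of the tropical Torelli map span a vanishing fraction of the top weight cohomology of $\A_g$.

\subsection{The Euler characteristic of \texorpdfstring{$\A_g$}{Ag}}

Harder showed that the orbifold Euler characteristic of $\A_g$ is $Z_{2g}$ \cite{Harder}. The classical Euler characteristic $\chit(\A_g)=\sum_i(-1)^i\dim H^i(\A_g;\Q)$ also receives a contribution from every torsion class of $\Sp_{2g}(\Z)$. Ta\"ibi has computed it for small $g$ \cite[Appendix]{HT}. For the commutative graph complex of odd rank, the contributions of automorphisms dominate \cite{Bor}. For $\A_g$, only the center matters in the limit.

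\begin{theorem}\label{thm:Ag}
$\chit(\A_g)=\bigl(2+\bigO(g^{-2g/11})\bigr)\prod_{i=1}^g\zeta(1-2i)$ as $g\to\infty$.
\end{theorem}

\subsection{Origins of the method}

Lefschetz numbers of involutions are a classical source of cohomology for arithmetic groups; see \cite{BLS}. The closest earlier work is that of Rohlfs \cite{Ro}, who studied the Lefschetz number of $\theta$ for congruence subgroups of $\SL_n(\Z)$ through Euler characteristics of orthogonal groups. Weselmann \cite{We} compared twisted Lefschetz numbers for general linear groups with ordinary ones for symplectic groups, which suggests the agreement of the odd case of Theorem~\ref{thm:lef} with Theorem~\ref{thm:Ag}.

What we add is an estimate for all the torsion terms at level one that is uniform as $n\to\infty$ (Proposition~\ref{prop:error}). The idea of bounding the mass of lattices with an automorphism by splitting them into eigenlattices goes back at least to Bannai's work on definite unimodular lattices \cite{Ba}. Our upper bound adapts van Woerden's volume argument for counting perfect forms \cite{vW}.

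\subsection{Outline}

Section~\ref{sec:sum} writes $\Lambda_n^\varepsilon$ and $\chit(\A_g)$ as sums over lattices with an automorphism of finite order. Section~\ref{sec:split} splits such a lattice into cyclotomic pieces and bounds the index of their sum. In Section~\ref{sec:mass}, we estimate the masses of the pieces. The leading terms are evaluated in Section~\ref{sec:main}. Section~\ref{sec:asymp} shows that all other terms are negligible and proves Theorems~\ref{thm:lef} and~\ref{thm:Ag}. Theorems~\ref{thm:GL} and~\ref{thm:top} are proved in Section~\ref{sec:vor}. All constants implied by the $\bigO$-notation are absolute.

\section{Lefschetz numbers as sums over bilinear forms}\label{sec:sum}

We write $\chi(\Gamma)\in\Q$ for the orbifold Euler characteristic of an arithmetic group $\Gamma$. It is multiplicative on direct products, and $\chi(\Gamma')=[\Gamma:\Gamma']\,\chi(\Gamma)$ for a subgroup $\Gamma'$ of finite index. Harder's formula reads $\chi(\Sp_n(\Z))=Z_n$ for even $n$.

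\begin{definition}
A \emph{periodic lattice} is a free abelian group $L$ of finite rank, together with a nondegenerate bilinear form $b\colon L\times L\to\Z$ and an automorphism $\sigma$ of finite order that preserves $b$. We require it to be of one of two types:
\begin{align*}
b(y,x)&=b(\sigma x,y)\quad\text{(linear type)},&
b(y,x)&=-b(x,y)\quad\text{(symplectic type)}.
\end{align*}
Isomorphisms preserve $b$ and commute with $\sigma$. We write $\det L$ for the determinant of $b$, and call $L$ \emph{unimodular} if $\det L=\pm1$.
\end{definition}

Let $\UU_n^{\mathrm{lin}}$ and $\UU_n^{\mathrm{sp}}$ be the sets of isomorphism classes of unimodular periodic lattices of rank $n$ of the two types.

\begin{proposition}\label{prop:sum}
These sets are finite, and
\begin{align*}
\Lambda_n^\varepsilon&\;=\sum_{L\in\UU_n^{\mathrm{lin}}}(\det L)^\varepsilon\,\chi(\Aut L),&
\chit(\A_g)&\;=\sum_{L\in\UU_{2g}^{\mathrm{sp}}}\chi(\Aut L).
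\end{align*}
\end{proposition}

\begin{proof}
An arithmetic group $\Gamma$ has a cocompact classifying space for proper actions \cite{Ji}, and hence finitely many conjugacy classes of elements of finite order. For a character $\psi\colon\Gamma\to\{\pm1\}$, a formula of K.~S.~Brown \cite{KB} (see also \cite{Hor}) states that
\begin{equation}\label{eq:brown}
\sum_i(-1)^i\dim H^i(\Gamma;\psi)\;=\;\sum_{[s]}\psi(s)\,\chi(C_\Gamma(s)).
\end{equation}
The sum runs over these conjugacy classes, and $C_\Gamma(s)$ is the centralizer. Up to isomorphism there is only one unimodular alternating form of rank $2g$. So the case $\Gamma=\Sp_{2g}(\Z)$, $\psi=1$ is the second identity.

For the first, put $G=\GL_n(\Z)$ and $\Gamma=G\rtimes\langle\theta\rangle$. This group is arithmetic: embed it into $\GL_{2n}(\Z)$ by sending $\gamma$ to $\gamma\oplus\theta(\gamma)$ and $\theta$ to the exchange of the two summands. Extend ${\det}^\varepsilon$ to a character $\psi$ of $\Gamma$ with $\psi(\theta)=1$, and let $\eta$ be the nontrivial character of $\Gamma/G$. Then $H^i(\Gamma;\psi)$ and $H^i(\Gamma;\psi\eta)$ are the $+1$ and $-1$ eigenspaces of $\theta$ on $H^i(G;{\det}^\varepsilon)$. For $s\in G\theta$, the $\Gamma$-conjugacy class of $s$ is a single $G$-conjugacy class, and $[C_\Gamma(s):C_G(s)]=2$. Subtracting the two instances of Eq.~\eqref{eq:brown} therefore gives
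\[
\Lambda^\varepsilon_n\;=\sum_{[s]\subset G\theta}\psi(s)\,\chi(C_G(s)).
\]
Write $s=B\theta$. Then $\gamma s\gamma^{-1}=(\gamma B\gamma^T)\theta$. So the $G$-conjugacy classes in $G\theta$ are the classes of unimodular forms $b(x,y)=xBy^T$ on row vectors, and $C_G(s)$ is the automorphism group of $b$. There is a unique automorphism $\sigma$ with $b(y,x)=b(\sigma x,y)$, and it preserves $b$. Its matrix is $B^TB^{-1}=s^{-2}$, so it has finite order exactly when $s$ does.
\end{proof}

For example, take $n=2$ and $\varepsilon=0$. The alternating form contributes $-\frac1{12}$, the four symmetric forms contribute $\frac18+\frac18+\frac14+\frac14$, and the two forms $\pm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ contribute $\frac16$ each. The total is $1$, as it must be since $\GL_2(\Z)$ is rationally acyclic.

\section{Splitting a lattice into cyclotomic pieces}\label{sec:split}

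Let $L$ be a periodic lattice of rank $n$. Let $\Phi_d$ be the $d$-th cyclotomic polynomial, $\varphi(d)$ its degree, and $\xi_d$ one of its roots. We define
\[
L_d=\{x\in L:\Phi_d(\sigma)x=0\},\qquad n_d=\operatorname{rank}L_d,\qquad k(L)=n-\max(n_1,n_2).
\]
We call $k(L)$ the \emph{defect} of $L$. It vanishes exactly when $\sigma=\pm1$.

For every polynomial $f$, we have $b(f(\sigma)x,y)=b(x,f(\sigma^{-1})y)$. Since the roots of $\Phi_d$ are closed under inversion, $b(L_c,L_d)=0$ for $c\ne d$. Hence each $L_d$ is a periodic lattice of the same type as $L$. If $L$ is unimodular, then
\begin{equation}\label{eq:det}
\prod_d|\det L_d|\;=\;\Bigl[L:\bigoplus_dL_d\Bigr]^2.
\end{equation}
The following bound is what makes the later estimates uniform: up to a factor $\log\log n$, the logarithm of the index is controlled by the defect alone.

\begin{proposition}\label{prop:index}
If $L$ has rank $n\ge3$ and defect $k$, then $\log\,[L:\bigoplus_dL_d]=\bigO(k\log\log n)$.
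\end{proposition}

\begin{proof}
Let $d$ be the largest index with $n_d\neq0$, and suppose $d\ge3$. Put $f=\prod_{c<d}\Phi_c$ and $L'=\ker f(\sigma)\subset L$. Then $L/L'$ is a torsion-free $\Z[\xi_d]$-module of rank $n_d/\varphi(d)$, and $f(\sigma)L\subset L_d$. With $N$ the norm of $\Q(\xi_d)$, it follows that
\[
[L:L'\oplus L_d]\;\le\;|Nf(\xi_d)|^{n_d/\varphi(d)}.
\]
For $c<d$, the number $\Phi_c(\xi_d)$ is a unit unless $c$ divides $d$. The product over the proper divisors $c$ of $d$ equals $d\,\xi_d^{-1}/\Phi_d'(\xi_d)$. The formula for the discriminant of $\Phi_d$ therefore gives $|Nf(\xi_d)|=\prod_{p|d}p^{\varphi(d)/(p-1)}$.

We repeat this step with $L'$ in place of $L$, until we reach a lattice $L''$ on which $\sigma^2=1$. The group $L''/(L_1\oplus L_2)$ is killed by $2$. It is a quotient of both $L''/L_1$ and $L''/L_2$, so its order is at most $2^{\min(n_1,n_2)}$. Altogether,
\[
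\log\Bigl[L:\bigoplus_dL_d\Bigr]\;\le\;\min(n_1,n_2)\log2+\sum_{d\ge3}n_d\sum_{p|d}\frac{\log p}{p-1}.
\]
If $n_d\ne0$, then $\varphi(d)\le n$ and so $d\le2n^2$. Thus $d$ has $\bigO(\log n)$ prime factors, and the inner sum is $\bigO(\log\log n)$ by Mertens' theorem. Finally, $\min(n_1,n_2)+\sum_{d\ge3}n_d=k$.
\end{proof}

For a family $\F$ of isomorphism classes of lattices with additional structure, we put
\[
\mass(\F)=\sum_{L\in\F}|\chi(\Aut L)|.
\]
The next lemma applies to periodic lattices and also to the Hermitian lattices of Section~\ref{sec:mass}. Ranks are taken over $\Z$.

\begin{lemma}\label{lmm:compare}
Let $J\ge1$. A lattice of rank $r$ has at most $J^{2r}$ sublattices, and at most $J^{2r}$ overlattices, of index at most $J$.

Let $\F$ and $\F'$ be families of rank $r$. Suppose that every member of $\F$ is isomorphic to a sublattice of index at most $J$ of some member of $\F'$, or that the same holds with overlattices. Then $\mass(\F)\le J^{2r}\mass(\F')$.
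\end{lemma}

\begin{proof}
In the Hermite normal form of a sublattice there are at most $J^r$ choices for the diagonal and then at most $J^{r-1}$ for the other entries. Overlattices are counted by duality.

For $M\in\F'$, the group $\Aut M$ acts on the finite set of sublattices, respectively overlattices, of index at most $J$. The stabilizer of such a lattice $L$ has finite index in $\Aut L$, because $M$ is one of finitely many lattices with a given index relative to $L$. Hence $|\chi(\Aut L)|$ is at most $|\chi(\Aut M)|$ times the size of the orbit of $L$. Now sum over all $M$ and all orbits.
\end{proof}

\section{The masses of the pieces}\label{sec:mass}

Fix one of the two types. For $r\ge1$ and $\Delta\ge1$, let $\F_d(r,\Delta)$ be the family of periodic lattices $L$ of this type with rank $r$, with $\Phi_d(\sigma)=0$, and with $|\det L|\le\Delta$. If $d=1$ and the type is linear, then $b$ is symmetric. In the other cases with $d\le2$, it is alternating.

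\begin{proposition}\label{prop:mass}
For $d\in\{1,2\}$,
\[
\log\mass\F_d(r,\Delta)\;\le\;\log|Z_r|+\bigO(r\log2\Delta).
\]
In the symmetric case with $r$ even, $\frac r2\log r$ may be subtracted from the right-hand side. For $d\ge3$,
\[
\log\mass\F_d(r,\Delta)\;\le\;\Bigl(\frac{r^2}8+\frac r4\Bigr)\log\frac{dr}{\varphi(d)}+\bigO(r^2+r\log\Delta).
\]
\end{proposition}

We will reduce this to the mass formula for maximal lattices, which we now recall. Let $V$ be one of the following.
\begin{enumerate}
\item A rational vector space of dimension $m\ge3$ with a nondegenerate symmetric form $b$. Put $G=\SO(V)$ and $E=\Q$. A lattice in $V$ is \emph{maximal} if it is maximal among those on which $b(x,x)\in2\Z$.
\item A vector space of dimension $m\geq 1$ over $\Q(\xi_d)$, $d\ge3$, with a nondegenerate Hermitian form $h$. Let $G$ be its unitary group, viewed over $\Q$, and let $E$ be the maximal real subfield of $\Q(\xi_d)$. A $\Z[\xi_d]$-lattice is \emph{maximal} if it is maximal among those on which $h(x,x)$ is integral.
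\end{enumerate}
The maximal lattices in $V$ form one genus. Define
\[
\mathcal L(V)=
\begin{cases}
Z_m&\text{in case (1) with $m$ odd,}\\
Z_{m-2}\,L(1-\frac m2,\psi)&\text{in case (1) with $m$ even,}\\
\prod_{i=1}^mL_E(1-i,\omega^i)&\text{in case (2).}
\end{cases}
\]
Here $\psi$ is the character of $\Q\bigl(((-1)^{m/2}\det b)^{1/2}\bigr)$, and $\omega$ is the quadratic character of $\Q(\xi_d)/E$. All $L$-functions are those of primitive characters.

\begin{theorem}[Mass formula \cite{Harder,Gross,GHY}]\label{thm:mass}
If $G(\R)$ has no compact maximal torus, then all arithmetic subgroups of $G$ have $\chi=0$. Otherwise, $\chi$ has the sign $(-1)^{s/2}$, where $s$ is the dimension of the symmetric space, and
\[
\sum_M|\chi(G_M)|\;=\;2^{1-\ell}\,[W:W_\R]\;|\mathcal L(V)|\,\prod_v\lambda_v.
\]
The sum runs over the $G(\Q)$-classes of maximal lattices $M$, with stabilizers $G_M$. Further, $\ell$ is the absolute rank of $G$, and $W_\R\subset W$ are the real and complex Weyl groups of a compact maximal torus; their index is at most $2^\ell$. The product runs over the finite places of $E$. If $q_v$ is the size of the residue field, then $0<\lambda_v\le q_v^m$. Moreover, $\lambda_v=1$ if $v\nmid 2\det M$ in case (1), and if $v$ is unramified in $\Q(\xi_d)$ and $M$ is self-dual at $v$ in case (2).
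\end{theorem}

The statements on vanishing and signs are Harder's Gauss--Bonnet theorem. The formula is Gross's evaluation of the Euler--Poincar\'e measure \cite[\S7 and Thm.~9.9]{Gross}, with Tamagawa number $2$, combined with the local factors that Gan, Hanke, and Yu tabulate in \cite[\S\S2--4]{GHY}. For definite $V$ it is Shimura's exact mass formula. We will need one exact entry of these tables. In case (1), if $m=2\ell+1$ and $p$ divides $\frac12\det M$ exactly once, then
\begin{equation}\label{eq:lambda}
\lambda_p=\tfrac12(p^\ell+w),\qquad\text{where $w=1$ if $G$ splits over $\Q_p$, and $w=-1$ otherwise.}
\end{equation}

We also need the sizes of the $L$-values. The functional equation and Stirling's formula give
\begin{equation}\label{eq:zeta}
\log|\zeta(1-j)|\;=\;j\log\frac{j}{2\pi e}+\bigO(\log j)\qquad\text{for even }j\ge2.
\end{equation}
For a primitive Dirichlet character $\psi$ of conductor $f$, we have $L(1-i,\psi)=-\frac1if^{i-1}\sum_{a=1}^f\psi(a)B_i(a/f)$. The Bernoulli polynomial $B_i$ is bounded by $i!$ on $[0,1]$, so
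\begin{equation}\label{eq:L}
|L(1-i,\psi)|\;\le\;(fi)^i\qquad\text{for }i\ge1.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
\emph{The alternating case.} By the normal form for alternating matrices, $L$ has index $|\det L|^{1/2}$ in a unimodular alternating lattice. Lemma~\ref{lmm:compare} bounds the mass by $\Delta^r|Z_r|$.

\emph{The symmetric case.} If $r\le2$, reduction theory gives $(2\Delta)^{\bigO(1)}$ classes. Their automorphism groups are finite or virtually cyclic, so $|\chi|\le1$ and the claim follows.

Let $r\ge3$. The vectors with even $b(x,x)$ form a sublattice of index at most $2$ in $L$. This sublattice has index at most $2\sqrt\Delta$ in a maximal lattice $M$, and $|\det M|\le4\Delta$. We apply Lemma~\ref{lmm:compare} twice. At the cost of a factor $(2\Delta)^{\bigO(r)}$, it then suffices to bound the mass of these $M$.

By the Hasse--Minkowski theorem, $V=M\otimes\Q$ is determined by its signature, by $\det M$, and by its Hasse invariants at the primes dividing $2\det M$. So there are at most $(r+1)(8\Delta)^2$ possible spaces. For each of them $\prod_p\lambda_p\le(8\Delta)^r$. Passing from $\SO(V)$ to the full orthogonal group halves the mass. By Theorem~\ref{thm:mass},
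\[
\mass\F_1(r,\Delta)\le(2\Delta)^{\bigO(r)}\max_V|\mathcal L(V)|.
\]
For odd $r$, this is the claim. For even $r$, the conductor of $\psi$ is at most $16\Delta$. Eqs.~\eqref{eq:zeta} and~\eqref{eq:L} give
\[
\log|\mathcal L(V)|\;\le\;\log|Z_{r-2}|+\tfrac r2\log(8\Delta r)\;=\;\log|Z_r|-\tfrac r2\log r+\bigO(r\log2\Delta).
\]

\emph{The case $d\ge3$.} Write $\xi=\xi_d$ and $R=\Z[\xi]$. Through $\sigma$, the lattice $L$ is an $R$-module of rank $m=r/\varphi(d)\le r/2$. We first replace $b$ by a Hermitian form.

The different of $R$ is generated by $\delta=\Phi_d'(\xi)$. So there is a unique sesquilinear form $h_0\colon L\times L\to R$ with $b=\mathrm{Tr}_{\Q(\xi)/\Q}(h_0/\delta)$. The symmetry of $b$ translates into
\[
\overline{h_0(y,x)}=u\,h_0(x,y),\qquad u=\tau\bar\delta/\delta,
\]
where $\tau=\xi$ for the linear type and $\tau=-1$ for the symplectic type. The element $u$ is a unit of absolute value $1$ in every complex embedding. Put $c=1+u$ if $u\ne-1$, and $c=\xi-\xi^{-1}$ otherwise. Then $c\neq0$ and $\bar cu=c$, so $h=c\,h_0$ is Hermitian with values in $R$. The pairs $(L,h)$ and the triples $(L,b,\sigma)$ have the same isomorphisms. All conjugates of $c$ have absolute value at most $2$. Hence the dual $L^\vee=\{x:h(x,L)\subset R\}$ satisfies
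\[
[L^\vee:L]=|Nc|^m\,|\det L|\le2^r\Delta.
\]

The different of $\Q(\xi)/E$ is generated by $\xi-\xi^{-1}$. Put $\widehat L=(\xi-\xi^{-1})^{-1}L^\vee$ and $J=4^r\Delta$, so that $[\widehat L:L]\le J$. On a maximal lattice $M\supset L$, the relative traces of the values of $h$ are integral. Thus $M\subset\widehat L$ and $[M:L]\le J$.

Call a finite place of $E$ \emph{bad} if it lies in the support of $\widehat L/L$. The product of $q_v$ over the bad places is at most $J$. Every other place is unramified in $\Q(\xi)$, and $M$ is self-dual there. It follows that $\prod_v\lambda_v\le J^m$.

By Landherr's theorem, the Hermitian space $V=L\otimes\Q$ is determined by its signatures and by the set of finite places at which its determinant is not a local norm. There are at most $(m+1)^{\varphi(d)/2}\le2^r$ choices of signatures. The places in question are bad, so their product is an ideal of $E$ of norm at most $J$. By Lemma~\ref{lmm:compare}, there are at most $J^{2r}$ such ideals. Theorem~\ref{thm:mass} and Lemma~\ref{lmm:compare} now give
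\[
\mass\F_d(r,\Delta)\;\le\;J^{\bigO(r)}\prod_{i=1}^m|L_E(1-i,\omega^i)|.
\]
Each factor is a product of $\varphi(d)/2$ Dirichlet $L$-values whose conductors divide $d$. By Eq.~\eqref{eq:L}, the whole product is at most $(dm)^{\varphi(d)m(m+1)/4}$. The exponent is $r(m+1)/4\le r^2/8+r/4$, and the claim follows.
\end{proof}

\section{The leading terms}\label{sec:main}

We now evaluate the part of the sums in Proposition~\ref{prop:sum} that comes from lattices of defect at most one.

\begin{proposition}\label{prop:main}
Let $n\ge3$. The lattices of defect at most $1$ contribute
\begin{enumerate}
\item $2Z_n$ to $\chit(\A_{n/2})$, if $n$ is even;
\item $\bigl(1+\bigO(n^{-n/3})\bigr)Z_n$ to $\Lambda_n^\varepsilon$, if $n$ is even;
\item $2Z_n$ to $\Lambda_n^0$, if $n$ is odd.
\end{enumerate}
\end{proposition}

The third case rests on an exact cancellation among the symmetric forms.

\begin{lemma}\label{lmm:odd}
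For odd $n\ge3$, the sum of $\chi(\Aut L)$ over all classes of unimodular symmetric lattices of rank $n$ is $Z_n$.
\end{lemma}

\begin{proof}
Write $n=2\ell+1$. Replacing $b$ by $-b$ pairs off the signatures. So it suffices to sum over the signatures $(p,q)=(n-2a,2a)$ with $0\le a\le\ell$ and to double the result.

The unimodular lattices of signature $(p,q)$ form one genus, in the space $V$ of the form $x_1^2+\dots+x_p^2-x_{p+1}^2-\dots-x_n^2$. As $n$ is odd, the even sublattice $M$ of such a lattice $L$ has discriminant group $\Z/4$. So $L$ is the only proper integral overlattice of $M$, and $M$ is maximal. Hence $L\mapsto M$ is a bijection onto the maximal lattices in $V$, and $\Aut L=\{\pm1\}\times G_M$.

At odd primes the local factor is $1$, and $\lambda_2=\frac12(2^\ell+w)$ by Eq.~\eqref{eq:lambda}. The sign $w$ is the local invariant at $2$ of the even Clifford algebra of $V$. This algebra splits at all odd primes. So $w$ equals its invariant at the real place, which is $1$ exactly when $p-q=n-4a\equiv\pm1\pmod 8$. Thus $w=(-1)^{a+\ell(\ell+1)/2}$.

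The symmetric space has dimension $pq$, which gives the sign $(-1)^a$, and $[W:W_\R]=\binom\ell a$. By Theorem~\ref{thm:mass}, the sum in question is
\[
2\sum_{a=0}^\ell(-1)^a\binom\ell a\frac{2^\ell+(-1)^{a+\ell(\ell+1)/2}}{2^{\ell+1}}\,|Z_n|\;=\;(-1)^{\ell(\ell+1)/2}\,|Z_n|.
\]
This equals $Z_n$, because $\zeta(1-2i)$ has the sign $(-1)^i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The form on $L_2$ is alternating, so $n_2$ is even. For $d\geq3$, the rank $n_d$ is a multiple of $\varphi(d)$ and hence even. So defect $1$ occurs only if $n$ is odd, the type is linear, $n_1=1$, and $n_2=n-1$.

In (1), we are left with the two classes $\sigma=\pm1$, each with automorphism group $\Sp_n(\Z)$.

In (2), the case $\sigma=-1$ is the alternating form. It has determinant $1$ and contributes $Z_n$. The case $\sigma=1$ consists of the symmetric forms. Their mass is at most $e^{\bigO(n)}n^{-n/2}|Z_n|$ by Proposition~\ref{prop:mass} with $\Delta=1$.

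In (3), the lattices of defect $0$ are symmetric and contribute $Z_n$ by Lemma~\ref{lmm:odd}. Suppose that the defect is $1$. Extend a basis of $L_2$ to a basis of $L$. Since $b(y,x)=-b(x,y)$ whenever $x\in L_2$, the matrix of $b$ has the shape $\left(\begin{smallmatrix}c&v\\-v^T&A\end{smallmatrix}\right)$ with $A$ alternating. An alternating matrix of odd size is singular, so the determinant of $b$ is $c\det A$. Hence $c=\pm1$ and $A$ is unimodular, and we can remove $v$ by a change of basis. So there are exactly two classes. Each has automorphism group $\{\pm1\}\times\Sp_{n-1}(\Z)$, and together they contribute $Z_{n-1}=Z_n$.
\end{proof}

\section{Asymptotic analysis of the remaining terms}\label{sec:asymp}

\begin{proposition}\label{prop:error}
For either type, the family of unimodular periodic lattices of rank $n$ and defect at least $2$ has mass $\bigO(n^{-n/11}|Z_n|)$ as $n\to\infty$.
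\end{proposition}

Before proving this, we record its consequence.

\begin{proof}[Proof of Theorems~\ref{thm:lef} and~\ref{thm:Ag}]
Split the sums in Proposition~\ref{prop:sum} according to the defect, and apply Propositions~\ref{prop:main} and~\ref{prop:error}.
\end{proof}

For a lattice of defect $k$, the gluing and all the local factors will cost $\exp(\bigO(kn\log\log n))$. The smaller automorphism group will save a fixed power of $n^{kn}$. The next lemma quantifies this saving. Put
\[
S(n,k)=\sum_{(n-k)/2<i\le n/2}2i.
\]

\begin{lemma}\label{lmm:gain}
Let $n\ge52$ and $2\le k\le n$. If $t,u\ge0$ satisfy $t+u=k$ and $t\le n-k$, then
\[
S(n,k)-\frac{t^2}4-\frac{u^2}8\;\ge\;\frac{kn}{20}.
\]
\end{lemma}

\begin{proof}
The term $i=\lfloor n/2\rfloor$ occurs in $S(n,k)$, so $S(n,k)\ge n-1$. If $k\le10$, the left-hand side is therefore at least $n-26\ge n/2\ge kn/20$.

Let $k\ge11$. The sum of $2i$ over $1\le i\le r/2$ lies between $(r^2-1)/4$ and $r^2/4+r/2$. Hence
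\[
S(n,k)\ge\frac{2k(n-k)+k^2}4-\frac n2-1,\qquad\text{while}\qquad
\frac{t^2}4+\frac{u^2}8\le\frac{k(n-k)}4+\frac{k^2}8.
\]
The difference is at least $\frac{kn}8-\frac n2-1\ge\frac{kn}{20}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:error}]
Fix the ranks $(n_d)_{d\ge1}$, with defect $k\ge2$, and let $\F$ be the family of unimodular periodic lattices with these ranks. Put $t=\min(n_1,n_2)$ and $u=\sum_{d\ge3}n_d$. Then $t+u=k$ and $t\le n-k$.

By Proposition~\ref{prop:index} and Eq.~\eqref{eq:det}, there is a number $\Delta\geq1$ with $\log\Delta=\bigO(k\log\log n)$ that bounds both $[L:\bigoplus_dL_d]$ and all $|\det L_d|$, for every $L\in\F$. Automorphisms commute with $\sigma$, so $\Aut(\bigoplus_dL_d)=\prod_d\Aut L_d$. Lemma~\ref{lmm:compare} gives
\[
\mass(\F)\;\le\;\Delta^{2n}\prod_{d\,:\,n_d\ne0}\mass\F_d(n_d,\Delta).
\]

We insert Proposition~\ref{prop:mass}. Its error terms add up to $\bigO(n\log2\Delta+k^2)$. Since $d/\varphi(d)=\bigO(\log\log n)$ whenever $n_d\neq0$, we have $\log(dn_d/\varphi(d))\le\log n+\bigO(\log\log n)$. Also $\sum_{d\ge3}n_d^2\le u^2$, and Eq.~\eqref{eq:L} gives $\log|Z_t|\le(t^2/4+t/2)\log n$. Terms of size $\bigO(k\log n)$ can be absorbed into the error, and we obtain
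\[
\log\mass(\F)\;\le\;\log|Z_{n-k}|+\Bigl(\frac{t^2}4+\frac{u^2}8\Bigr)\log n+\bigO(kn\log\log n).
\]

By Eq.~\eqref{eq:zeta}, $\log|\zeta(1-2i)|=2i\log n+\bigO(n)$ for $1\le i\le n/2$. The quotient $Z_n/Z_{n-k}$ has at most $k$ such factors, so
\[
\log|Z_n|-\log|Z_{n-k}|=S(n,k)\log n+\bigO(kn).
\]
Together with Lemma~\ref{lmm:gain}, this shows that
\[
\mass(\F)\;\le\;|Z_n|\,\exp\Bigl(-\frac{kn}{20}\log n+\bigO(kn\log\log n)\Bigr).
\]

The ranks $n_d$ are determined by the characteristic polynomial of $\sigma$. This is $(x\mp1)^{n-k}$ times a monic integer polynomial of degree $k$ whose coefficients have absolute value at most $2^k$. So there are $\exp(\bigO(k^2))$ choices of ranks with defect $k$, and this factor is absorbed by the error term. For large $n$, the total mass in defect $k$ is therefore at most $|Z_n|\,n^{-kn/22}$, uniformly in $k$. Summing over $k\ge2$ completes the proof.
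\end{proof}

\section{Betti numbers and the Voronoi complex}\label{sec:vor}

Summing Eq.~\eqref{eq:zeta} over the even $j\le n$ gives
\begin{equation}\label{eq:Z}
\log|Z_n|\;=\;\frac{n^2}4\log\frac{n}{2\pi e^{3/2}}+\bigO(n\log n).
\end{equation}
This will supply the lower bounds in Theorems~\ref{thm:GL} and~\ref{thm:top}. For the upper bounds we recall Voronoi's reduction theory; see \cite{EGS}.

Put $\nu=n(n+1)/2$. Let $Q$ be a positive definite form with minimum $1$ on $\Z^n\setminus\{0\}$. Let $D(Q)$ be the cone spanned by the matrices $xx^T$, where $x\in\Z^n$ and $Q(x)=1$. The form is \emph{perfect} if $\dim D(Q)=\nu$. The cones of the perfect forms cover $P_n$, have disjoint interiors, and fall into finitely many $\GL_n(\Z)$-orbits. Their faces that meet $P_n$ are the \emph{Voronoi cells}. The orbits of these cells generate the \emph{Voronoi complex} $V^{(n)}$. By Poincar\'e duality, its rational homology is $H(\GL_n(\Z);{\det}^{n+1})$, up to a change of grading. In the same way, the $\SL_n(\Z)$-orbits compute $H(\SL_n(\Z);\Q)$.

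\begin{proposition}\label{prop:cells}
The number of $\SL_n(\Z)$-orbits of Voronoi cells is at most $\exp\bigl(\frac54n^2\log n+\bigO(n^2)\bigr)$.
\end{proposition}

\begin{proof}
Up to a factor $2$, we may count $\GL_n(\Z)$-orbits. Choose one perfect form $Q$ from each orbit, and triangulate $D(Q)$ without adding rays. Let $t(Q)$ be the number of maximal simplicial cones in the triangulation. Every face of $D(Q)$ is the smallest face containing some cone of the triangulation. So $D(Q)$ has at most $2^\nu t(Q)$ faces, and it suffices to bound $\sum_Qt(Q)$.

Use the measure $dX=\prod_{i\le j}dX_{ij}$. Each maximal simplicial cone is spanned by integer matrices $X$ with $\tr(QX)=1$. The integral of $e^{-\tr(QX)}$ over it is the absolute value of the determinant of these generators, which is at least $1$. Minkowski's lattice point theorem gives $(\det Q)^{1/n}\ge1/n$. By the inequality of arithmetic and geometric means, $\tr(QX)\ge(\det X)^{1/n}$ on $P_n$. Therefore
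\[
t(Q)\;\le\;\int_{D(Q)}e^{-(\det X)^{1/n}}dX.
\]

The stabilizer of $D(Q)$ is finite. It embeds into $\GL_n(\Z/3)$ and so has order at most $3^{n^2}$. By homogeneity,
\[
\sum_Qt(Q)\;\le\;3^{n^2}\int_{P_n/\GL_n(\Z)}e^{-(\det X)^{1/n}}dX\;=\;3^{n^2}\,\nu!\;v_n,
\]
where $v_n$ is the volume of the part of $P_n/\GL_n(\Z)$ with $\det X\le1$. Minkowski \cite{Mi} proved that
\[
v_n=\frac2{n+1}\prod_{i=2}^n\pi^{-i/2}\,\Gamma(i/2)\,\zeta(i).
\]
So $\log v_n=\frac14n^2\log n+\bigO(n^2)$. Since $\log\nu!=n^2\log n+\bigO(n^2)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GL}]
We have $\dim H(\GL_n(\Z);\Q)\ge|\Lambda_n^0|$. So the first inequality follows from Theorem~\ref{thm:lef} and Eq.~\eqref{eq:Z}. The second holds because restriction to a subgroup of finite index is injective in rational cohomology. The third follows from Proposition~\ref{prop:cells}.
\end{proof}

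For the last theorem, let $a_g=\dim\Gr^W_{g(g+1)}H(\A_g;\Q)$, which by Poincar\'e duality is also $\dim W_0H_c(\A_g;\Q)$. Let $b_g$ be the total dimension of the rational homology of $V^{(g)}$. We use the following results.
\begin{enumerate}
\item The top weight cohomology of $\A_g$ is the homology of the perfect cone complex $P^{(g)}$, and there is an exact sequence $0\to P^{(g-1)}\to P^{(g)}\to V^{(g)}\to0$ \cite{BBCMMW}.
\item We have $a_1=a_2=0$, while $W_0H_c^6(\A_3;\Q)$ and $W_0H_c^{10}(\A_5;\Q)$ are nonzero; see \cite{BBCMMW}.
\item The sum $\bigoplus_{g\ge0}W_0H_c(\A_g;\Q)$ is a connected Hopf algebra, bigraded by genus and degree, and cocommutative with signs given by the degree \cite{BCGP}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
By (1), $a_g\le a_{g-1}+b_g$. The upper bound follows by induction from Proposition~\ref{prop:cells}.

The classes of genus $3$ and $5$ in (2) have even degree. They are primitive, because every term of their reduced coproducts has a factor of genus $1$ or $2$. By the Milnor--Moore and Poincar\'e--Birkhoff--Witt theorems, multiplication by a nonzero primitive element of even degree is injective. Hence $a_{g+3}\ge a_g$ and $a_{g+5}\ge a_g$.

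Every integer that is at least $8$ is a sum of threes and fives, so $a_g\ge a_h$ for all $h\le g-8$. Using (1) again, we find
\[
2a_g\;\ge\;a_{g-8}+a_{g-9}\;\ge\;b_{g-8}\;\ge\;|\Lambda_{g-8}^{\varepsilon}|,\qquad\text{where }\varepsilon\equiv g+1\pmod2.
\]
Theorem~\ref{thm:lef} covers this value of $\varepsilon$ for both parities of $g$. The shift by $8$ changes Eq.~\eqref{eq:Z} only by $\bigO(g\log g)$, and the lower bound follows.
\end{proof}

\end{document}
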